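\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\Stars}{\mathcal{S}}
\newcommand{\Modes}{\mathcal{M}}

\begin{document}

\title[Graph Products of Hyperbolic Groups]{Embedding Graph Products of Hyperbolic Groups into Brin-Thompson Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every graph product of finitely many hyperbolic groups embeds demonstratively into some Brin-Thompson group~$nV$. In particular, every hyperbolic group embeds into some~$nV$, whether or not it is virtually special. For a right-angled Artin group one can take $n$ to be the chromatic number of the defining graph, and this is optimal whenever the chromatic number equals the clique number.
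\end{abstract}

\maketitle

\section{Introduction}

The \newword{Brin-Thompson group} $nV$, introduced in~\cite{Brin}, consists of the homeomorphisms of a product of $n$ Cantor sets that are given piecewise by prefix replacements. These groups are simple~\cite{Brin2} and of type~$F_\infty$~\cite{FMWZ}. An embedding of a group $G$ into $nV$ is \newword{demonstrative} if there is a nonempty open set $U$ with $g(U)\cap U=\emptyset$ for all $g\ne1$ in~$G$. If such an embedding exists, then $G$ is \newword{demonstrable} for~$nV$~\cite{BlSa}.

Given a finite simple graph $\Gamma$ and a group $G_v$ for each vertex~$v$, the \newword{graph product} is obtained from the free product of the $G_v$ by making $G_v$ and $G_w$ commute whenever $v$ and $w$ are adjacent. If every $G_v$ is~$\Z$, this is the \newword{right-angled Artin group}~$A_\Gamma$. Belk, Bleak and Matucci~\cite{BBM} embedded $A_\Gamma$ demonstratively into~$nV$, where $n$ is the number of vertices plus the number of non-edges of~$\Gamma$. Kato~\cite{Kato} found an embedding for which $n$ is the number of non-edges. Salo~\cite{Salo} then showed that every right-angled Artin group embeds into~$2V$, as does every graph product of subgroups of the topological full group of a full shift that satisfy a linear look-ahead condition. His embeddings preserve a Bernoulli measure, so for infinite groups they are not demonstrative.

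We replace $\Z$ by arbitrary hyperbolic groups, and we also lower the dimension needed for a demonstrative embedding of~$A_\Gamma$. Write $\chi(\Gamma)$ for the chromatic number of $\Gamma$ and $\omega(\Gamma)$ for its clique number.

\begin{theorem}\label{thm:main}
Let\/ $\Gamma$ be a finite simple graph.
\begin{enumerate}
\item Every graph product of hyperbolic groups over\/ $\Gamma$ embeds demonstratively into some~$nV$.
\item The group $A_\Gamma$ embeds demonstratively into $nV$ for $n=\chi(\Gamma)$, and does not embed demonstratively into $nV$ for any $n<\omega(\Gamma)$.
\end{enumerate}
\end{theorem}

Part~(2) gives the exact dimension for all perfect graphs, including all bipartite and all chordal graphs. If the embedding need not be demonstrative, then the dimension can be made independent of the graph.

\begin{theorem}\label{thm:uniform}
If each vertex group is demonstrable for~$nV$, then the graph product over any finite simple graph embeds into~$(n+1)V$. In particular, for each finite collection of hyperbolic groups, a single Brin-Thompson group contains all finite graph products of members of the collection.
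\end{theorem}

Taking every vertex group to be $\Z$ and $n=1$ recovers Salo's theorem for finitely generated right-angled Artin groups.

Bleak and Salazar-D\'iaz~\cite[Proposition~3.6]{BlSa} showed that the restricted wreath product $nV\wr G$ embeds into $nV$ whenever $G$ is demonstrable for~$nV$. This gives the following.

\begin{corollary}
If $G$ is a graph product of finitely many hyperbolic groups, then $nV\wr G$ embeds into $nV$ for some~$n$. If $G=A_\Gamma$, this holds for $n=\chi(\Gamma)$.
\end{corollary}

As observed in~\cite{BBM}, a group embeds into $nV$ as soon as one of its finite-index subgroups does. Hence we obtain:

\begin{corollary}\label{cor:hyp}
Every hyperbolic group embeds into some~$nV$. More generally, so does every group that virtually embeds into a graph product of finitely many hyperbolic groups.
\end{corollary}

The hyperbolic groups reached by \cite{BBM} and \cite{Salo} through right-angled Artin groups are the virtually special ones. These include no infinite group with property~(T), and so no cocompact lattice in $\mathrm{Sp}(m,1)$ for $m\ge2$. Corollary~\ref{cor:hyp} also gives a new proof of the theorem of Belk, Bleak, Matucci and Zaremsky~\cite{BBMZ} that hyperbolic groups embed into finitely presented simple groups.

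The main work lies in the case of a single hyperbolic group. We first map the group, by a finite automaton, into a discrete model of real hyperbolic space (Section~\ref{sec:hyp}). We then store a point of this model on finitely many stacks, so that a step to a neighboring point alters only the tops of the stacks (Section~\ref{sec:tame}). The difficulty is that the group must act on \emph{all} stack contents, including those that do not describe any point. We deal with this by reading each inconsistency as the start of a fresh copy of the model.

We do not know whether the dimensions that we obtain are optimal in general.

\begin{question}
What is the least $n$ for which $A_\Gamma$ is demonstrable for~$nV$ when $\omega(\Gamma)<\chi(\Gamma)$? Is there one $n$ such that every hyperbolic group embeds into~$nV$?
\end{question}

\begin{remark}\label{rem:intro}
We add some comments on related work.
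\begin{enumerate}
\item Theorem~\ref{thm:main} has coarse geometric precursors. Hyperbolic groups embed quasi-isometrically into products of binary trees~\cite{BDS}, and $\chi(\Gamma)$ trees suffice for right-angled Coxeter and Artin groups~\cite{DrSc,Rull}. The number of trees needed for $A_\Gamma$ is also unknown in general~\cite{BBP}. None of these results provides an action by prefix replacements.\smallskip
\item By Proposition~\ref{prop:asdim}, no single $n$ works for \emph{demonstrative} embeddings of all hyperbolic groups.\smallskip
\item Our method also embeds every finitely generated contracting self-similar group, such as the Grigorchuk group, into some~$nV$ (Corollary~\ref{cor:selfsim}). This contradicts Theorem~1.1 of the preprint~\cite{KoSh}, which asserts that finitely generated torsion subgroups of $nV$ are finite. We have not identified the faulty step there.
\end{enumerate}
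\end{remark}

\section{Graph Products and Hyperbolic Groups}

Consider a word $g_1\cdots g_m$ in a graph product, where $1\neq g_i\in G_{v_i}$. It is \newword{reduced} if between any two letters with the same vertex $v$ there is a letter whose vertex is neither equal nor adjacent to~$v$. Any shortest word for an element is reduced. We will use the following variant of the standard ping-pong lemma (compare \cite[Theorem~2.1]{BBM}).

\begin{lemma}\label{lem:pingpong}
Let a graph product act on a set~$X$, and let $S_v\subseteq X$ be subsets satisfying the following conditions:
\begin{enumerate}
\item $g(X-S_v)\subseteq S_v$ for all $g\ne1$ in~$G_v$.
\item If $v$ and $w$ are adjacent, then $G_v$ preserves~$S_w$.
\item If $v$ and $w$ are distinct and not adjacent, then $S_v\cap S_w=\emptyset$.
\end{enumerate}
Then $U=X-\bigcup_v S_v$ satisfies $g(U)\cap U=\emptyset$ for all $g\neq1$.
\end{lemma}

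\begin{proof}
Call $v$ \emph{initial} for a reduced word $g_1\cdots g_m$ if there is an $i$ such that $v=v_i$ and all of $v_1,\dots,v_{i-1}$ are adjacent to~$v$. Fix $x\in U$. We show by induction on $m$ that $g_1\cdots g_m(x)\in S_v$ if and only if $v$ is initial. This is clear for $m=0$. Since $v_1$ is not initial for $g_2\cdots g_m$, the case $v=v_1$ follows from~(1). The case where $v$ is adjacent to $v_1$ follows from~(2), and the remaining case follows from~(3). Every nonempty reduced word has an initial vertex, so the lemma follows.
\end{proof}

We describe hyperbolic groups by automata. A relation between words is \newword{regular} if it is accepted by a finite automaton that reads the words simultaneously from left to right, with padding at the end. A function with finite range is regular if its fibres are. Any relation defined from regular relations by a first-order formula is again regular \cite[Section~1.4]{ECHLPT}, and we use this freely.

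For a word~$u$, let $u_j$ be its prefix of length~$j$, with $u_j$ empty for $j\le0$. Let $u^-$ be $u$ with its last letter deleted. A \newword{contracting language} is a nonempty prefix-closed regular language~$L$, together with a reflexive, symmetric, regular relation $\sim$ between words of $L$ of equal length, such that for some positive integers $\Delta$ and~$N_0$:
\begin{enumerate}
\item[(C1)] Each word is related to at most $\Delta$ words.
\item[(C2)] If $u\sim v$, then $u_j\sim v_j$ for all $j\le|u|$.
\item[(C3)] If $u\sim v\sim w$ and $|u|=j$, then $u_{j-N_0}\sim w_{j-N_0}$.
\end{enumerate}
A permutation $g$ of $L$ is \newword{tame} if its graph is regular and there is a constant $C$ such that, for every~$u$, deleting at most $C$ final letters from each of $u$ and $g(u)$ yields related words.

\begin{proposition}\label{prop:language}
Every hyperbolic group acts freely on a contracting language in such a way that its generators are tame.
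\end{proposition}

\begin{proof}
Fix a finite symmetric generating set, with word metric~$d$, and let $L$ be the prefix-closed language of shortlex normal forms. Then $L$ is regular, and so is right multiplication by each generator \cite[Sections~2.5 and~3.4]{ECHLPT}. Choose an integer $\delta\ge1$ such that geodesic triangles are $\delta$-thin. Thus, for $u,w\in L$,
\[
d(u_j,w_j)\le\delta\qquad\text{whenever}\qquad j\le\tfrac12\bigl(|u|+|w|-d(u,w)\bigr).
\]
Write $u\sim v$ if $|u|=|v|$ and $d(u_j,v_j)\le\delta$ for all $j\le |u|$. This relation is regular, since an automaton can keep track of~$u_j^{-1}v_j$. Conditions (C1) and (C2) are clear, and the displayed inequality gives (C3) with $N_0=\delta$. Let $g$ act by sending $u$ to the normal form of~$ug^{-1}$. If $g$ is a generator, the same inequality gives $u_{|u|-1}\sim g(u)_{|u|-1}$, so $g$ is tame.
\end{proof}

\section{The Groups $nV$ and $XV$}

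Let $\C=\{0,1\}^\omega$, and let $R$ be a finite set. We refer to the first coordinate of a point of $R\times\C^n$ as its \newword{register} and to the other $n$ coordinates as its \newword{stacks}. A \newword{subcube} is a set of the form $\{r\}\times w_1\C\times\dots\times w_n\C$, where the $w_i$ are finite words. Between any two subcubes there is a \newword{canonical map}, which replaces the register and the $n$ prefixes. A \newword{rearrangement} is a bijection between clopen sets that is canonical on each piece of a finite partition into subcubes. The rearrangements of a clopen set $X$ onto itself form a group~$XV$, and $nV$ is the case $X=\C^n$.

Every nonempty clopen set is a finite disjoint union of subcubes, and halving one of them raises their number by one. So any two nonempty clopen sets $X\subseteq R\times\C^n$ and $X'\subseteq R'\times\C^n$ are related by a rearrangement. In particular, $XV$ is conjugate to~$nV$, and it suffices to construct our embeddings in~$XV$.

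A \newword{complete code} for a nonempty finite set assigns a binary word to each element, in such a way that every point of $\C$ begins with the word of exactly one element. Such codes always exist; a singleton is coded by the empty word. They allow us to use any finite alphabet with at least two letters on a stack.

The next proposition gives the lower bound in Theorem~\ref{thm:main}(2), since $A_\Gamma$ contains $\Z^{\omega(\Gamma)}$. The use of asymptotic dimension here follows Matte Bon~\cite{MaBo}, and the monotonicity argument is from~\cite{BST}.

\begin{proposition}\label{prop:asdim}
A finitely generated group that is demonstrable for $nV$ has asymptotic dimension at most~$n$.
\end{proposition}

\begin{proof}
Make $\C$ into a graph by joining each $\xi$ to $0\xi$ and~$1\xi$. Each component has bounded degree and at most one cycle, so it has asymptotic dimension at most~$1$. Every $nV$-orbit lies in a product $P$ of $n$ components, and every element of $nV$ moves the points of the orbit a bounded distance. If $x$ lies in the demonstration set~$U$, then $g\mapsto g(x)$ is therefore an injective $K$-Lipschitz map from the left Cayley graph of $G$ to~$P$, for some~$K$.

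Given~$r$, cover $P$ by $n+1$ families of uniformly bounded sets, such that distinct sets in one family are more than $Kr$ apart. The preimages of these sets have bounded cardinality, so their $r$-connected components have bounded diameter. These components form $n+1$ uniformly bounded $r$-separated families covering~$G$.
\end{proof}

\section{Embedding Graph Products}

Throughout this section, each $G_v$ is a demonstrative subgroup of~$nV$. We may discard trivial vertex groups. For each~$v$, choose a subcube $U_v$ that is disjoint from its images under the nontrivial elements of~$G_v$. Then $U_v$ and $\C^n-U_v$ are both nonempty.

The construction in \cite{BBM} devotes a stack to each non-edge. We use a finite register instead, and let vertices of the same color share their stacks.

\begin{theorem}\label{thm:chromatic}
The graph product is demonstrable for $kV$, where $k=n\,\chi(\Gamma)$.
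\end{theorem}

\begin{proof}
Properly color $\Gamma$ with $\chi(\Gamma)$ colors. Let $P$ be the collection of sets $\{v,w\}$ such that $v$ and $w$ are not adjacent, allowing $v=w$. With $\circ$ a new symbol, put
\[
X\;=\;\prod_{p\in P}\bigl(p\cup\{\circ\}\bigr)\;\times\;\prod_{\text{colors}}\C^n .
\]
Let $X_v$ be the product of the factors indexed by the sets $p\ni v$ and by the color of~$v$. Let $S_v'\subset X_v$ be the set on which all of these $p$-coordinates equal~$v$, and let $S_v$ be its preimage in~$X$. Choose a rearrangement $\theta_v\colon X_v\to\C^n$ that takes $X_v-S'_v$ onto~$U_v$. Let $g\in G_v$ act by $\theta_v^{-1}g\theta_v$ on~$X_v$, and trivially on the other factors.

If $v$ and $w$ are adjacent, then $X_v$ and $X_w$ have no factor in common. So we obtain an action of the graph product, and condition~(2) of Lemma~\ref{lem:pingpong} holds. Condition~(1) holds by the choice of~$U_v$. Condition~(3) holds because the $\{v,w\}$-coordinate cannot equal both $v$ and~$w$. Finally, $X-\bigcup_v S_v$ is open and contains the points whose $p$-coordinates all equal~$\circ$.
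\end{proof}

The group $\Z$ is demonstrable for~$1V$: use the element with prefix replacements $00\mapsto0$, $01\mapsto10$, $1\mapsto11$, and the set $01\C$. This completes the proof of Theorem~\ref{thm:main}(2).

We next prove the first assertion of Theorem~\ref{thm:uniform}. The extra stack holds a list saying which vertex group may act next. The choice of subword at the end of the proof follows Salo~\cite{Salo}.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $W$ be the vertex set together with~$\circ$, and let $X=W\times\C^n\times W^\omega$. Let $N_v$ consist of $\circ$ and the vertices that are neither equal nor adjacent to~$v$. Put
\[
S_v=\{v\}\times\C^n\times W^\omega,\qquad T_v=N_v\times\C^n\times vW^\omega .
\]
Choose a rearrangement $\theta_v\colon(N_v\cup\{v\})\times\C^n\to\C^n$ that takes $N_v\times\C^n$ onto~$U_v$. Identify $S_v\cup T_v$ with $\C^n\times W^\omega$ by
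\[
(v,\xi,\pi)\mapsto(\theta_v(v,\xi),\pi),\qquad (w,\xi,v\pi)\mapsto(\theta_v(w,\xi),\pi)\quad(w\in N_v).
\]
Let $G_v$ act on $S_v\cup T_v$ through the factor~$\C^n$, and trivially elsewhere. Every nontrivial element of $G_v$ then sends each point $(w,\xi,v\pi)\in T_v$ to a point of the form $(v,\xi',\pi)$. If $v$ and $w$ are adjacent, then $S_v\cup T_v$ and $S_w\cup T_w$ are disjoint. So we obtain an action of the graph product.

Let $g_m\cdots g_1$ be a nonempty reduced word with $g_i\in G_{v_i}$. Put $i_1=1$, and let $i_{t+1}$ be the least $i>i_t$ with $v_i\in N_{v_{i_t}}$, for as long as one exists. Let $i_r$ be the last index obtained. Since the word is reduced, every letter with index strictly between $i_t$ and $i_{t+1}$ (or greater than~$i_r$, if $t=r$) has vertex adjacent to~$v_{i_t}$. Such a letter fixes $S_{v_{i_t}}$ pointwise. Hence the word sends $(\circ,\xi,v_{i_1}\cdots v_{i_r}\pi)$ into~$S_{v_{i_r}}$, and the action is faithful.
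\end{proof}

To finish the proofs of Theorems \ref{thm:main} and~\ref{thm:uniform}, it remains to show that each hyperbolic group is demonstrable for some~$nV$. (It is then demonstrable for all larger~$n$.)

\section{Embedding Groups of Tame Permutations}\label{sec:tame}

Fix $d\ge1$, and let $A=\{0,1\}^d$. For $k\ge1$, let $B_k=\{0,\dots,2^{k-1}-1\}^d$, and put
\[
Y_d=\{(k,z)\mid k\ge1,\ z\in B_k\}.
\]
We call $k$ the \newword{level} of $(k,z)$. A \newword{move} in $Y_d$ goes \emph{down} from $(k,z)$ to $(k+1,2z+a)$ for some $a\in A$, or \emph{up} in the reverse direction, or \emph{across} to $(k,z\pm e_i)$. The moves make $Y_d$ into a graph. Write $z=\sum_{j=1}^k2^{k-j}a_j$ with digits $a_j\in A$, so that $a_1=0$, and identify $(k,z)$ with the word $a_2\cdots a_k$. Each kind of move is then a regular relation.

Let $I$ be a finite set, and let $\Omega\subseteq Y_d\times I$ be nonempty and regular. A permutation of $\Omega$ is \newword{tame} if its graph is regular and it moves the $Y_d$-coordinate a bounded distance. This section is devoted to the following theorem.

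\begin{theorem}\label{thm:tame}
A group $G$ generated by finitely many tame permutations of\/ $\Omega$ embeds into $nV$ for $n=2\cdot3^d$. If some point of\/ $\Omega$ has trivial stabilizer, then the embedding is demonstrative.
\end{theorem}

\subsection*{Assigning levels to stacks}
We index the stacks by $\Sigma=\Z/2\times(\Z/3)^d$. For $y=(k,z)$, let $z_j=\lfloor z/2^{k-j}\rfloor$, where rounding is done coordinatewise. For $0\le j<k$, define
\[
v_j=v_j(y)=z_j+a_{j+1}=\lceil z_{j+1}/2\rceil,\qquad s_j=s_j(y)=(j\bmod2,\ v_j\bmod3)\in\Sigma .
\]
Note that $v_0=0$ and $s_j\neq s_{j-1}$. For $1\le j<k$ we have
\[
\alpha_j\;:=\;v_j-2v_{j-1}\;=\;a_{j+1}-a_j\;\in\;\{-1,0,1\}^d .
\]
(These are the signed digits of Booth's recoding~\cite{Booth}.) We will store information about level~$j$ on the stack~$s_j$. The next lemma says that a move across affects only one level, and that the relevant information is not buried.

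\begin{lemma}\label{lem:exposed}
Let $y=(k,z)$ and $y'=(k,z+e_i)$ lie in~$Y_d$, and let $a_{j+1}$ be the last digit of $y$ whose $i$th coordinate is~$0$. Then $j\ge1$, $v_j(y')=v_j(y)+e_i$, and $v_l(y')=v_l(y)$ for all $l\ne j$. Moreover,
\[
s_l(y)\notin\{s_j(y),\,s_j(y'),\,s_{j-1}(y)\}\qquad\text{for }j<l<k.
\]
\end{lemma}

\begin{proof}
We have $j\ge1$ because $z+e_i\in B_k$. Only $i$th coordinates matter, so we suppress the others. Let $p=z_j$, and note that $z_1,\dots,z_j$ are the same for $y$ and~$y'$. For $l\ge j$, the number $z_{l+1}$ equals $2^{l-j}(2p+1)-1$ for $y$ and $2^{l-j}(2p+1)$ for~$y'$. So $v_j$ changes from $p$ to $p+1$, while $v_l=2^{l-j-1}(2p+1)$ for both points when $l>j$.

Now let $l>j$, and work modulo~$3$. If $l-j$ is even, then $v_l\equiv p+2$, which differs from $p$ and~$p+1$. If $l-j$ is odd, then $v_l\equiv2p+1$. On the other hand $2v_{j-1}\in\{p,p+1\}$, so $v_{j-1}\equiv2p$ or $v_{j-1}\equiv2p+2$.
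\end{proof}

Fix a finite symmetric generating set of $G$ consisting of tame permutations. Choose a deterministic finite automaton over~$A$ whose state $q(y)$, after reading $y=(k,z)$, determines the following regular data:
\begin{enumerate}
\item[(Q1)] The residues $k\bmod2$ and $z\bmod6$.
\item[(Q2)] For each $i\le d$ and $b\in\{0,1\}$, whether one of $a_2,\dots,a_k$ has $i$th coordinate~$b$, and if $a_{j+1}$ is the last such digit, the residues $j\bmod2$ and $z_{j+1}\bmod12$.
\item[(Q3)] For each $t\in I$, whether $(y,t)\in\Omega$, and if so, for each generator~$g$, the $I$-coordinate of $g(y,t)$ and the lexicographically first shortest sequence of moves from $y$ to its $Y_d$-coordinate.
\end{enumerate}
Let $Q$ be the set of reachable states, and write $q\cdot a$ for the transitions. By~(Q1), the state $q=q(y)$ determines the last digit $a(q)=a_k$ and the stack $s(q)=s_{k-1}(y)$.

\subsection*{Patterns and packets}
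Adjoin a symbol $\bot$ to~$Q$, with $\bot\cdot a=\bot$. A \newword{pattern} is a function $E\colon\Z^d\to Q\cup\{\bot\}$. Its \newword{subdivision} $\Phi E$ is the pattern $\Phi E(2z+a)=E(z)\cdot a$. Its \newword{star} at $v\in\Z^d$ is the function $E[v]$ on $A$ given by $a\mapsto E(v-a)$. The star $E[v]$ determines $\Phi E$ on $2v+\{-2,-1,0,1\}^d$. Hence for each $\alpha\in\{-1,0,1\}^d$ there is a function~$F_\alpha$ such that, for all $E$ and~$v$,
\[
\Phi E[2v+\alpha]=F_\alpha(E[v]).
\]

Let $D_k$ be the pattern equal to $q(k,z)$ at each $z\in B_k$ and to $\bot$ elsewhere. Then $\Phi D_k=D_{k+1}$. The finite set $\Stars$ of all stars of all the $D_k$ is therefore closed under each~$F_\alpha$, and it has at least two elements. Choose $M\ge2$ so that every element of $\Stars$ is a star of one of $D_1,\dots,D_M$.

For $1\le m\le M$, let $P_m$ be the pattern that has period $2^M$ in each coordinate and agrees with $D_m$ on $[0,2^M)^d$. Since $B_m\subseteq[0,2^M-1)^d$, we have $P_m[v]=D_m[v]$ for $v\in[0,2^M)^d$. All other stars of $D_m$ are constantly~$\bot$, as is $P_1[(2,\dots,2)]$. So the stars of $P_1,\dots,P_M$ are exactly the elements of~$\Stars$. For each $\sigma\in\Stars$, fix a translate $E^\sigma$ of some $P_m$ with $E^\sigma[0]=\sigma$.

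A \newword{mode} is either the symbol~$*$, meaning ``continue'', or a pair $(m,u)$ with $1\le m\le M$ and $u\in(\Z/2^M)^d$, meaning ``restart''. We translate modes by $*+v=*$ and $(m,u)+v=(m,u+v)$. A \newword{history} of length $r\ge0$ is a tuple $h=(\sigma_0;\mu_1,\dots,\mu_r)$, where $\sigma_0\in\Stars$ and the $\mu_j$ are modes. It defines patterns $E_0=E^{\sigma_0}$ and
\[
E_j=\begin{cases}\Phi E_{j-1}&\text{if }\mu_j=*,\\ P_m(\,\cdot+u)&\text{if }\mu_j=(m,u),\end{cases}
\]
all of whose stars lie in~$\Stars$.

For $\sigma,\sigma'\in\Stars$, let $\Modes(\sigma,\sigma')$ consist of the modes $(m,u)$ with $P_m[u]=\sigma$, together with $*$ if $\sigma=\sigma'$. This set always contains a restart. Fix complete codes $c$ for $\Stars$ and $c_{\sigma,\sigma'}$ for $\Modes(\sigma,\sigma')$. The \newword{packets} of the history $h$ are the binary words $w_0(0)=c(\sigma_0)$ and, for $j\ge1$ and $v\in\Z^d$,
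\[
w_j(v)=c(\sigma)\,c_{\sigma,\sigma'}(\mu_j+v),\qquad\text{where }\sigma=E_j[v]\text{ and }\sigma'=\Phi E_{j-1}[v].
\]
This makes sense because $\mu_j+v\in\Modes(\sigma,\sigma')$. For a fixed history, a packet depends only on $j$ and~$v$.

Given $y\in Y_d$ of level~$k$, a history $h$ of length $k-1$, and $\xi\in\C^\Sigma$, define $\langle y,h,\xi\rangle\in\C^\Sigma$ as follows. Start with~$\xi$, and for $j=0,1,\dots,k-1$ in turn, prepend $w_j(v_j(y))$ to the stack~$s_j(y)$.

\begin{lemma}\label{lem:parse}
For fixed~$y$, every point of\/ $\C^\Sigma$ has the form $\langle y,h,\xi\rangle$ for exactly one pair $(h,\xi)$.
\end{lemma}

\begin{proof}
Given a point, do the following for $j=k-1,\dots,1$. Read a word $c(\sigma_j)$ at the front of the stack~$s_j$, and a word $c(\sigma_{j-1})$ at the front of the different stack~$s_{j-1}$. Put $\sigma_j'=F_{\alpha_j}(\sigma_{j-1})$, and read the word $c_{\sigma_j,\sigma_j'}(\nu_j)$ that follows~$c(\sigma_j)$. Delete these two words from the stack~$s_j$. At the end, delete $c(\sigma_0)$ from the stack~$s_0$, and let $\xi$ be what remains.

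Since the codes are complete, this is always possible. Let $h=(\sigma_0;\nu_1-v_1,\dots,\nu_{k-1}-v_{k-1})$. By induction on~$j$, we have $\Phi E_{j-1}[v_j]=\sigma_j'$ and $E_j[v_j]=\sigma_j$; the second equality uses $\nu_j\in\Modes(\sigma_j,\sigma_j')$. So the deleted words are the packets of~$h$, and the point is $\langle y,h,\xi\rangle$. Conversely, applying the procedure to any $\langle y,h,\xi\rangle$ returns $h$ and~$\xi$.
\end{proof}

\subsection*{The encoding}
Let $Z$ be the set of tuples $(m,y,h,\xi)$, where $1\le m\le M$, $y\in Y_d$, $h$ is a history of length $m-1$, and $\xi\in\C^\Sigma$. Moves act on $Z$ by changing only~$y$. Let $R_0$ be the finite set of such triples $(m,y,h)$ in which $y$ has level at most~$m$, and let $R=R_0\sqcup Q$. For $y$ of level~$k$, define
\[
\Psi(m,y,h,\xi)=\begin{cases}\bigl((m,y,h),\ \xi\bigr)&\text{if }k\le m,\\[2pt] \bigl(q(y),\ \langle y,h^+,\xi\rangle\bigr)&\text{if }k>m.\end{cases}
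\]
Here $h^+$ extends $h$ to length $k-1$ by the modes $\mu_m=(m,0)$ and $\mu_j=*$ for $j>m$. For the patterns of~$h^+$ we have
\begin{equation}\label{eq:live}
E_j[v_j(y)]=D_j[v_j(y)]\qquad(m\le j<k).
\end{equation}
This holds for $j=m$ because $v_m\in[0,2^M)^d$, and it follows for larger $j$ by applying the~$F_{\alpha_j}$.

Let $X\subseteq R\times\C^\Sigma$ consist of $R_0\times\C^\Sigma$ and the pairs $(q,\eta)\in Q\times\C^\Sigma$ that satisfy the following condition: if $a=a(q)$ and the stack $s(q)$ of $\eta$ begins with~$c(\sigma)$, then $\sigma(a)\cdot a=q$. This set is clopen. It contains $\Psi(Z)$ by~\eqref{eq:live}, since $v_{k-1}-a_k=z_{k-1}$.

\begin{proposition}\label{prop:dense}
The map $\Psi$ is injective, and its image is dense in~$X$.
\end{proposition}

\begin{proof}
Each point of $R_0\times\C^\Sigma$ has exactly one preimage. For $(q,\eta)\in X$ with $q\in Q$, we define a \emph{reading step}. Let $a=a(q)$, read $c(\sigma)$ at the front of the stack~$s(q)$, and put $q^-=\sigma(a)$. Since $q^-\cdot a=q$, we have $q^-\in Q$, and the stacks $s(q^-)$ and $s(q)$ have different parities. Read $c(\sigma^-)$ at the front of the stack~$s(q^-)$, and put $\sigma'=F_{a-a(q^-)}(\sigma^-)$. Then read the word $c_{\sigma,\sigma'}(\nu)$ that follows~$c(\sigma)$. Let $\eta^-$ be the result of deleting $c(\sigma)\,c_{\sigma,\sigma'}(\nu)$ from~$\eta$.

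Suppose that $(q,\eta)=\Psi(m,y,h,\xi)$, where $y$ has level~$k$, and let $y^-$ be the point above~$y$. By~\eqref{eq:live} we have $q^-=q(y^-)$, so the step deletes exactly the packet $w_{k-1}(v_{k-1})$. If $k=m+1$, then $\nu=(m,v_m)$ and $\eta^-=\langle y^-,h,\xi\rangle$. If $k>m+1$, then $\nu=*$ and $(q^-,\eta^-)=\Psi(m,y^-,h,\xi)$.

Now let $(q,\eta)$ be arbitrary. There are two cases.
\begin{enumerate}
\item Suppose that $\nu=(m,u)$. Then $P_m(u-a)=\sigma(a)=q^-\neq\bot$. So $u-a$ is congruent modulo $2^M$ to a unique $z\in B_m$, and $y^-=(m,z)$ has state~$q^-$. Put $y=(m+1,2z+a)$, and write $\eta^-=\langle y^-,h,\xi\rangle$ using Lemma~\ref{lem:parse}. Then $q(y)=q$, $v_m(y)\equiv u$ and $\sigma^-=E_{m-1}[v_{m-1}]$. Hence the deleted word is the packet $w_m(v_m)$ of~$h^+$, and $(q,\eta)=\Psi(m,y,h,\xi)$. By the previous paragraph and Lemma~\ref{lem:parse}, there is no other preimage.\smallskip
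\item Suppose that $\nu=*$. Then $\sigma=\sigma'$. Evaluating at $a$ gives $q^-=\sigma^-(a^-)\cdot a^-$, where $a^-=a(q^-)$, so $(q^-,\eta^-)\in X$. If $(q^-,\eta^-)=\Psi(m,y^-,h,\xi)$ and $y$ is obtained by moving down from $y^-$ with digit~$a$, then the deleted word is the last packet for~$y$, and $(q,\eta)=\Psi(m,y,h,\xi)$. So the preimages of $(q,\eta)$ correspond bijectively to those of $(q^-,\eta^-)$.
\end{enumerate}
Each occurrence of case~(2) lowers the level of a preimage by one. So a point has exactly one preimage if repeated reading eventually reaches case~(1), and none otherwise.

Suppose that reading never reaches case~(1), and let $\ell\ge1$. Each step deletes a nonempty word and there are finitely many stacks. So some step deletes a word $c(\sigma)\,c_{\sigma,\sigma}(*)$ that lies beyond position $\ell$ in its stack of~$\eta$. Replace this occurrence of $c_{\sigma,\sigma}(*)$ by the codeword of a restart in $\Modes(\sigma,\sigma)$. The earlier steps do not inspect the altered part of the stack, and this step now falls under case~(1). We have thus found a point of $\Psi(Z)$ with the same register as $(q,\eta)$ and the same first $\ell$ symbols on every stack.
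\end{proof}

Using~$\Psi$, we regard moves as partial maps of~$\Psi(Z)$. Call such a map \newword{local} if there is a finite partition of $X$ into subcubes such that on each one the map agrees, wherever it is defined, with a single canonical map. Compositions of local maps are local.

\begin{proposition}\label{prop:local}
Every move is local.
\end{proposition}

\begin{proof}
Consider $\Psi(m,y,h,\xi)$ with $y=(k,z)$. We must show that the register and prefixes of bounded length determine a prefix replacement that performs the move. If $k\le m$, the register contains $m$, $y$ and~$h$, so this is clear. Assume that $k>m$, and let $q=q(y)$. The star $\tau=E_{k-1}[v_{k-1}]$ can be read at the front of the stack~$s(q)$.

\emph{Down, with digit~$a$.} Change the register to $q\cdot a$, and prepend $c(\sigma)\,c_{\sigma,\sigma}(*)$ to the stack $s(q\cdot a)$, where $\sigma=F_{a-a(q)}(\tau)$.

\emph{Up.} Perform a reading step. In case~(2) the result is $(q^-,\eta^-)$. In case~(1) we learn $m$ and~$y$. The procedure of Lemma~\ref{lem:parse} then recovers $h$ and $\xi$ by deleting at most $M$ further packets.

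\emph{Across, to $y'=(k,z\pm e_i)$.} Since $z=2v_{k-1}-a(q)$, the new register $D_k(z\pm e_i)$ is determined by $q$ and~$\tau$, by~\eqref{eq:live}. Let $j$ be the level given by Lemma~\ref{lem:exposed}, with the roles of $y$ and $y'$ exchanged if the sign is negative. All packets other than the $j$th are the same for $y$ and~$y'$, and lie on the same stacks. By~(Q2), the register determines
\[
s_j(y),\quad s_j(y'),\quad s_{j-1}(y),\quad \alpha_j(y),\quad \alpha_j(y').
\]
By Lemma~\ref{lem:exposed}, the packets $w_j(v_j(y))$ and $w_{j-1}(v_{j-1}(y))$ are at the fronts of their stacks, and the new packet $w_j(v_j(y'))$ belongs at the front of the stack~$s_j(y')$.

It remains to compute the new packet. Read $\sigma^-=E_{j-1}[v_{j-1}]$. Knowing $F_{\alpha_j(y)}(\sigma^-)$, we can read the whole of the old packet, including the mode $\nu=\mu_j+v_j(y)$. The new packet is $c(\sigma)\,c_{\sigma,\sigma'}(\nu\pm e_i)$, where
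\[
\sigma'=F_{\alpha_j(y')}(\sigma^-),\qquad
\sigma=\begin{cases}\sigma'&\text{if }\nu=*,\\ P_{m'}[u\pm e_i]&\text{if }\nu=(m',u).\end{cases}
\]
Note that this computation is equally valid for $j<m$ and for $j\ge m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Let $Z_\Omega$ be the set of pairs $(\Psi(m,y,h,\xi),t)$ with $(y,t)\in\Omega$. Since $\Psi$ is injective, $G$ acts faithfully on $Z_\Omega$ by acting on $(y,t)$ and leaving $m$, $h$ and $\xi$ alone. By~(Q3), the register and $t$ determine whether $(y,t)\in\Omega$. So by Proposition~\ref{prop:dense}, the set $Z_\Omega$ is dense in a clopen subset $X_\Omega$ of $X\times I$. We regard $t$ as part of the register.

By~(Q3) again, each generator acts by a sequence of moves and a change of~$t$, both determined by the register. By Proposition~\ref{prop:local}, it therefore extends to a continuous, piecewise canonical map $X_\Omega\to X_\Omega$. By density, the extensions satisfy all of the relations of~$G$, and in particular they are invertible. Thus $G$ embeds into $X_\Omega V\cong nV$, where $n=|\Sigma|=2\cdot3^d$.

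If $(y,t)$ has trivial stabilizer, fix any $m$ and~$h$. The subcube $\{(\Psi(m,y,h,\xi),t)\mid\xi\in\C^\Sigma\}$ is then disjoint from its image under every $g\ne1$.
\end{proof}

\section{Embedding Hyperbolic Groups}\label{sec:hyp}

By Proposition~\ref{prop:language}, the following theorem completes the proofs of Theorems \ref{thm:main} and~\ref{thm:uniform}.

\begin{theorem}\label{thm:contracting}
A group generated by finitely many tame permutations of a contracting language $L$ embeds into some~$nV$. If some word has trivial stabilizer, then the embedding is demonstrative.
\end{theorem}

We will map $L$ into some $Y_d$ and apply Theorem~\ref{thm:tame}. The map is a finite-state version of the embeddings of Assouad~\cite{Assouad} and Bonk and Schramm~\cite{BoSc}: each coordinate is a sum of bump functions at different scales.

For words of equal length, let $\rho(u,v)\in\{0,1,\dots,\infty\}$ be their distance in the graph defined by~$\sim$. By (C2), passing to prefixes does not increase~$\rho$. By (C3), if $|u|=|v|=j$, then
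\begin{equation}\label{eq:halve}
\rho(u_{j-tN_0},v_{j-tN_0})\le\lceil\rho(u,v)/2^t\rceil\qquad\text{for all }t\ge0.
\end{equation}

\begin{lemma}\label{lem:color}
There is a regular coloring of $L$ by finitely many colors such that distinct words $u,v$ of equal length with $\rho(u^-,v^-)\le4$ have different colors.
\end{lemma}

\begin{proof}
Choose $t$ with $2^t\ge4\Delta$, and let $\ell=tN_0+1$. Give each word shorter than $\ell$ its own color. Link two of the remaining words $u,v$ if they have the same length, have the same last $\ell$ letters, and satisfy $\rho(u^-,v^-)\le4$.

Suppose that $\Delta+1$ distinct words are connected by links, and let $u$ be one of them. Each of these words $v$ satisfies $\rho(u^-,v^-)\le4\Delta$. By~\eqref{eq:halve}, deleting the last $\ell$ letters of each gives $\Delta+1$ distinct words related to $u_{|u|-\ell}$, contrary to~(C1). So each component has at most $\Delta$ elements. Color a word by its last $\ell$ letters and its lexicographic rank in its component. This is a first-order definition, so the coloring is regular.
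\end{proof}

Let $N=7N_0+1$, and fix a color~$\kappa$. Put $b(u)=1$ if some word of color $\kappa$ lies within $\rho$-distance $2$ of~$u$, and $b(u)=0$ otherwise. Define $f=f_\kappa\colon L\to\Z_{\ge0}$ recursively. It is zero on the empty word, and for $|u|=j\ge1$,
\[
f(u)=8\,b(u)+\tilde f(u^-),\qquad\text{where}\quad \tilde f(p)=\min_{x\in L,\ |x|=j-1}\bigl(4f(x_{j-N})+\rho(p,x)\bigr).
\]
On words of a given length, $\tilde f$ is $1$-Lipschitz with respect to~$\rho$, and hence $f$ is $9$-Lipschitz.

\begin{lemma}\label{lem:recursion}
For $|u|=j\ge1$ we have
\begin{equation}\label{eq:bounds}
4\min\{f(w)\mid w\sim u_{j-N}\}\;\le\; f(u)\;\le\;4f(u_{j-N})+8 .
\end{equation}
Moreover, $e(u)=f(u)-4f(u_{j-N})$ is a regular function with values in $[-36,8]$.
\end{lemma}

\begin{proof}
Put $p=u^-$. The upper bound comes from taking $x=p$. If $r=\rho(p,x)$ is finite, then $\rho(p_{j-N},x_{j-N})\le\lceil r/128\rceil$ by~\eqref{eq:halve}, so
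\[
4f(x_{j-N})+r\;\ge\;4f(p_{j-N})-36\lceil r/128\rceil+r .
\]
For $r>128$, the right side exceeds $4f(p_{j-N})$. Hence every $x$ attaining the minimum has $\rho(p,x)\le128$, and so $x_{j-N}\sim u_{j-N}$. This proves~\eqref{eq:bounds}. Since $f$ is $9$-Lipschitz, it also gives $e(u)\in[-36,8]$.

List the words within distance $2$ of $u$ in lexicographic order, and let $\Pi(u)$ be the corresponding list of differences $f(w)-f(u)$. Then $\Pi$ takes finitely many values. If $\rho(w,u)\le2$ and $\rho(w^-,x)\le128$, then $\rho(x_{j-N},u_{j-N})\le2$ by~\eqref{eq:halve}. Let $\theta(u)$ record, for each $w$ in the list for~$u$, the value $b(w)$ and the set of pairs
\[
\bigl(\rho(w^-,x),\ \text{position of $x_{j-N}$ in the list for $u_{j-N}$}\bigr)\qquad\text{with }\rho(w^-,x)\le128 .
\]
The function $\theta$ has finite range and a first-order definition, so it is regular.

Together, $\theta(u)$ and $\Pi(u_{j-N})$ determine $f(w)-4f(u_{j-N})$ for every $w$ in the list for~$u$. They therefore determine $e(u)$ and~$\Pi(u)$. So $e$ is computed by an automaton that computes $\theta$ on each prefix and remembers the last $N$ values of~$\Pi$.
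\end{proof}

\begin{lemma}\label{lem:separate}
Let $u,u'\in L$ have equal length, and suppose that $j$ is the least index with $\rho(u_j,u'_j)>2$. If $\kappa$ is the color of~$u_j$, then $f_\kappa(u_{j+iN})>f_\kappa(u'_{j+iN})$ for all $i\ge0$ with $j+iN\le|u|$.
\end{lemma}

\begin{proof}
Note that $j\ge1$ and $\rho(u_{j-1},u'_{j-1})\le2$. Any $w$ within distance $2$ of $u'_j$ satisfies $w\ne u_j$ and $\rho(w^-,u_{j-1})\le4$, so it does not have color~$\kappa$. Thus $b(u'_j)=0$ and $f(u'_j)=\tilde f(u'_{j-1})$. On the other hand, any $w$ within distance $2$ of $u_j$ has $b(w)=1$ and $\rho(w^-,u'_{j-1})\le4$. Hence
\[
f(w)\;\ge\;8+\tilde f(u'_{j-1})-4\;=\;f(u'_j)+4 .
\]

Let $\lambda(v)$ denote the minimum of $f$ on the $\rho$-ball of radius $2$ about~$v$. We have just shown that $\lambda(u_j)\ge f(u'_j)+4$. By \eqref{eq:halve} and the lower bound in~\eqref{eq:bounds}, we have $\lambda(v)\ge4\lambda(v_{|v|-N})$ for every nonempty~$v$. Combining this with the upper bound in~\eqref{eq:bounds} gives
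\[
f(u_{j+iN})\;\ge\;4^i\bigl(f(u'_j)+4\bigr)\;>\;4^if(u'_j)+\tfrac83(4^i-1)\;\ge\;f(u'_{j+iN}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contracting}]
Let $d$ be $N$ times the number of colors. For $u\in L$, let $k=\lfloor|u|/N\rfloor$, and define
\[
z(u)=\bigl(f_\kappa(u_{kN-r})\bigr)_{\kappa,\;0\le r<N}\in\Z^d,\qquad y(u)=(2k+3,\,z(u)).
\]
By~\eqref{eq:bounds}, each coordinate of $z(u)$ is at most $\frac83(4^k-1)<2^{2k+2}$. So $y(u)\in Y_d$. The map $y$ has the following three properties.

\emph{Its fibres have bounded size.} Suppose that $y(u)=y(u')$. Every $j$ with $1\le j\le kN$ satisfies $j+iN=kN-r$ for some $i\ge0$ and $0\le r<N$. So Lemma~\ref{lem:separate} gives $\rho(u_{kN},u'_{kN})\le2$. By~(C1), this leaves boundedly many possibilities for~$u'$.

\emph{It is Lipschitz.} If $u\sim v$, then $y(u)$ and $y(v)$ have the same level and are at distance at most~$9d$. Also, either $y(u)=y(u^-)$, or $y(u)$ is two levels below $y(u^-)$ and $z(u)-4z(u^-)\in[-36,8]^d$. Hence, for each tame permutation $g$ of~$L$, the distance from $y(u)$ to $y(g(u))$ is bounded.

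\emph{Its graph is regular after grouping letters.} Cut $u$ into $k$ blocks of length $N$ and one shorter, possibly empty, block. Cut the word of $y(u)$ into $k+1$ blocks of length~$2$. Treat the blocks as letters. The $(\kappa,r)$-coordinate of $z(u)$ is
\[
\sum_{i=1}^k4^{k-i}\,e_\kappa(u_{iN-r}),
\]
and by Lemma~\ref{lem:recursion} an automaton reading $u$ can compute these bounded digits. It can compare this expansion with a proposed standard expansion in base~$4$ by storing the difference between the values read so far. If the two expansions represent the same number, this difference stays below a fixed bound, so finitely many states suffice.

Now let $t(u)$ be the rank of $u$ in its fibre, in the shortlex order, and let $\Omega=\{(y(u),t(u))\mid u\in L\}$. The bijection $L\to\Omega$ is regular after grouping letters. Regularity of a relation is unaffected when all of its words are grouped into blocks of the same fixed length. So $\Omega$ is regular, and tame permutations of $L$ become tame permutations of~$\Omega$. The result now follows from Theorem~\ref{thm:tame}.
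\end{proof}

We end with the application mentioned in Remark~\ref{rem:intro}. Recall from~\cite{Nek} that a faithful self-similar action on finite words is \newword{contracting} if there is a finite set $\mathcal N$ of group elements that contains all sufficiently deep sections of each element.

\begin{corollary}\label{cor:selfsim}
Every finitely generated contracting self-similar group embeds into some~$nV$.
\end{corollary}

\begin{proof}
We may assume that $\mathcal N$ is symmetric, contains~$1$, and is closed under taking sections. Let $L$ be the set of all words, written backwards, and put $u\sim g(u)$ for $g\in\mathcal N$. Each group element has finitely many sections, and regular relations between words of equal length remain regular under reversal. So $\sim$ and the graph of each element are regular. Condition (C1) holds because $\mathcal N$ is finite, and (C2) holds because it is closed under sections. Applying the contracting property to the elements of $\mathcal N^2$ gives~(C3), and applying it to the generators shows that they are tame. Now apply Theorem~\ref{thm:contracting}.
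\end{proof}

\end{document}
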